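\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title{Zeros in one variable and mixing for the hard-core model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barvinok's interpolation method applies to the hard-core model at $\lambda>0$ when the partition functions, as polynomials in one variable, have no zeros in a domain joining $0$ to $\lambda$. On general bounded degree graphs, the known derivations of rapid mixing from absence of zeros need a separate complex variable for every vertex. We show that one variable is enough.

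For any family of bounded degree graphs closed under induced subgraphs, Barvinok's condition implies spectral independence and $O(n\log n)$ mixing of the Glauber dynamics. It also implies multivariate zero-freeness near every point of the domain, real or not. We identify a form of correlation decay, lying between strong and very strong spatial mixing, that is equivalent to absence of zeros near $[0,\lambda]$. The results on mixing and multivariate zero-freeness extend to spin systems with any number of states, where the single variable may be the inverse temperature.

The proof regards a marginal as a function of the set of vertices that are present, and applies inequalities for bounded polynomials on the discrete cube.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite graph and let $\mathcal I_G$ be the collection of its independent sets. The \emph{hard-core model} at \emph{fugacity} $\lambda>0$ selects $I\in\mathcal I_G$ with probability proportional to $\lambda^{|I|}$. Its partition function has a univariate and a multivariate version,
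\[
Z_G(\lambda)=\sum_{I\in\mathcal I_G}\lambda^{|I|}
\qquad\text{and}\qquad
Z_G(\vec\lambda)=\sum_{I\in\mathcal I_G}\prod_{v\in I}\lambda_v .
\]

There are three general methods for approximating $Z_G(\lambda)$, and each expresses the absence of a phase transition in its own way. Weitz's algorithm~\cite{Wei} uses decay of correlations. Monte Carlo algorithms use rapid mixing of the Glauber dynamics, which is often established through \emph{spectral independence}~\cite{ALO,CLV21}. The interpolation method of Barvinok~\cite{Bar}, made polynomial-time on bounded degree graphs by Patel and Regts~\cite{PR17}, uses absence of complex zeros in the spirit of Yang and Lee~\cite{YL}. It requires that the \emph{univariate} polynomials $Z_G$ do not vanish on a fixed connected open set containing $0$ and $\lambda$. One would like to know how these conditions are related on an arbitrary family of bounded degree graphs.

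On lattices, the relations between analyticity and decay of correlations go back to Lebowitz and Penrose~\cite{LP} and to Dobrushin and Shlosman~\cite{DS}. For general families of bounded degree, Regts~\cite{Reg}, improving on Gamarnik~\cite{Gam}, proved that absence of zeros implies strong spatial mixing; see~\cite{SY} for other two-state models. The rate of decay obtained there need not compensate for the exponential growth of balls, so it does not give rapid mixing. In the other direction, Peters, Regts and Reppekus~\cite{PRR} proved that a stronger property, \emph{very strong spatial mixing} (VSSM), implies absence of zeros. They observed that the converse is false and asked whether some converse holds. Absence of zeros has also been derived from Markov chain arguments~\cite{LWYY} and from coupling independence~\cite{SS26}.

A route from zeros to rapid mixing was found by Alimohammadi, Anari, Shiragur and Vuong~\cite{AASV} and by Chen, Liu and Vigoda~\cite{CLV24}. It starts from zero-freeness of the \emph{multivariate} polynomial. The reason is that one has to bound the sum of the absolute values of the influences of a vertex, and for this each fugacity is moved in its own direction. Moving all fugacities together only controls the signed sum, which may be small because of cancellation. This leaves open whether the interpolation method can succeed on a family where the Glauber dynamics is slow.

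We show that it cannot, provided the family is closed under taking induced subgraphs.

\begin{main}
Let $\GG$ be a family of bounded degree graphs closed under taking induced subgraphs. Let $U\subseteq\CC$ be a connected open set containing $0$ such that $Z_G(\lambda)\ne0$ for all $G\in\GG$ and $\lambda\in U$. Let $\lambda^\star\in U$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is an $\varepsilon>0$ such that $Z_G(\vec\lambda)\neq0$ for all $G=(V,E)\in\GG$ and all $\vec\lambda\in B(\lambda^\star,\varepsilon)^V$.
\item If $\lambda^\star>0$, then the hard-core model on $\GG$ is spectrally independent at $\lambda^\star$, and the Glauber dynamics on every $n$-vertex graph in $\GG$ mixes in $O(n\log n)$ steps.
\end{enumerate}
\end{main}

The exponent in the running time of the interpolation method depends on $U$ and on the maximum degree. In~(2) these only affect the implied constant.

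In Section~\ref{ss:defs} we introduce the form of correlation decay behind this theorem, and state versions for arbitrary multi-affine polynomials and for general spin systems. Section~\ref{ss:si} explains the consequences for mixing, and Section~\ref{ss:approach} outlines the proof.

\subsection{Definitions and main results}\label{ss:defs}

A \emph{domain} is a connected open subset of $\CC$. We identify a set $S\subseteq V$ with its indicator vector $\one_S\in\{0,1\}^V$. For a graph $G=(V,E)$ we write $Z_S$ for the partition function of the induced subgraph $G[S]$, and $B_G(v,\ell)$ for the set of vertices at distance at most $\ell$ from $v$. Put
\[
Q_v(S)=Q_v(S;\lambda):=\frac{Z_{S\setminus\{v\}}(\lambda)}{Z_S(\lambda)},
\qquad R_v(S):=\frac1{Q_v(S)}-1 .
\]
For $\lambda>0$ these are the probability that $v$ is unoccupied in $G[S]$ and the occupation ratio at $v$.

A boundary condition in the hard-core model amounts to deleting vertices. \emph{Strong spatial mixing} (SSM) asks that a boundary condition at distance $\ell$ from $v$ affects the ratio at $v$ by an amount exponentially small in $\ell$. Thus $Q_v(S)$ is close to some function of $S\cap B_G(v,\ell)$. We ask in addition that this function has low degree.

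\begin{defn}\label{def:lsm}
A family $\GG$ closed under taking induced subgraphs satisfies \emph{low-degree spatial mixing} (LSM) at $\lambda\in\CC$ if $Z_G(\lambda)\ne0$ for all $G\in\GG$, and there are $C>0$ and $\alpha\in(0,1)$ with the following property. For every $G=(V,E)\in\GG$, $v\in V$ and $\ell\ge0$ there is a polynomial $P_\ell$ of degree at most $\ell$ in the variables $x_u$, $u\in B_G(v,\ell)$, such that
\[
|Q_v(S;\lambda)-P_\ell(\one_S)|\le C\alpha^\ell\qquad\text{for all }S\subseteq V.
\]
\end{defn}

The definition involves only one value of $\lambda$, and for $\lambda>0$ it is a statement about probabilities.

\begin{thm}\label{thm:lsm}
Let $\GG$ be a family of bounded degree graphs closed under taking induced subgraphs.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the polynomials $Z_G$, $G\in\GG$, have no zeros in a domain $U\ni0$, then $\GG$ satisfies LSM at every point of $U$.
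\item If $\GG$ satisfies LSM at $\lambda^\star\in\CC\setminus\{0\}$, then there is an $\varepsilon>0$ such that $Z_G(\vec\lambda)\neq0$ for all $G=(V,E)\in\GG$ and $\vec\lambda\in B(\lambda^\star,\varepsilon)^V$.
\item At every $\lambda>0$, VSSM implies LSM, and LSM implies SSM.
\end{enumerate}
\end{thm}

We recall the definition of VSSM in Section~\ref{sec:proofs}. Parts (b) and (c) contain the main theorem of~\cite{PRR}, and part (a) supplies the converse that fails for VSSM. The multivariate polynomials of bounded degree graphs have no zeros in a fixed polydisc around the origin~\cite{SS05}. Hence (a), (b) and compactness of the interval give the following equivalence.

\begin{cor}
Let $\GG$ be as in Theorem~\ref{thm:lsm} and let $\lambda^\star>0$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The univariate polynomials $Z_G$, $G\in\GG$, have no zeros in some neighbourhood of $[0,\lambda^\star]$.
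\item For some $\varepsilon>0$ we have $Z_G(\vec\lambda)\ne0$ whenever $G\in\GG$, $\lambda\in[0,\lambda^\star]$ and $\vec\lambda\in B(\lambda,\varepsilon)^{V(G)}$.
\item The family $\GG$ satisfies LSM at every $\lambda\in(0,\lambda^\star]$.
\end{enumerate}
\end{cor}

For example, claw-free graphs have only negative real zeros~\cite{CS}. Those of maximum degree at most $\Delta$ therefore satisfy LSM on all of $\CC\setminus(-\infty,0)$, although VSSM can fail for them~\cite{PRR}.

The passage from one variable to many does not need a graph. A polynomial $p\in\CC[x_v:v\in V]$ is \emph{multi-affine} if it has degree at most one in each variable. We write $p_S(z):=p(z\one_S)$.

\begin{thm}\label{thm:poly}
For every domain $U\ni0$ and compact set $K\subset U$ there is an $\varepsilon>0$ such that the following holds. Let $V$ be any finite set and let $p\in\CC[x_v:v\in V]$ be multi-affine. Suppose that
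\begin{enumerate}[label=\textup{(\roman*)}]
\item for all $S\subseteq V$ the polynomial $p_S$ has no zeros in $U$;
\item for all $v\in S\subseteq V$ the polynomial $p_S-p_{S\setminus\{v\}}$ either vanishes identically or has no zeros in $U\setminus\{0\}$.
\end{enumerate}
Then $p(x)\neq0$ whenever $\|x-z\one_S\|_\infty\le\varepsilon$ for some $z\in K$ and $S\subseteq V$.
\end{thm}

For the independence polynomial we have $Z_S-Z_{S\setminus\{v\}}=\lambda Z_{S\setminus B_G(v,1)}$, so (i) implies (ii). Part~(1) of the Main Theorem is therefore a special case.

Our arguments do not depend on a tree recursion, and they apply to models with any number $q\ge2$ of states. Let $U\ni0$ be a domain. Let $A(z)$ be a symmetric $q\times q$ matrix and $b(z)\in\CC^q$ a vector, both holomorphic on $U$, such that
\begin{equation}\label{eq:base}
A_{ac}(0)=1\quad\text{and}\quad b_a(0)>0\qquad\text{for all }a,c\in[q].
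\end{equation}
The main example is $A_{ac}(z)=e^{zH_{ac}}$, where $z$ is the inverse temperature; zeros in this variable are called Fisher zeros. A \emph{boundary condition} $\tau$ assigns states to some of the vertices of $G$, and the other vertices are \emph{free}. Define
\[
Z^\tau_G(z):=\sum_{\substack{\sigma:V\to[q]\\ \sigma\text{ extends }\tau}}\ \prod_{v\text{ free}}b_{\sigma_v}(z)\prod_{\substack{uv\in E\\ u\text{ or }v\text{ free}}}A_{\sigma_u\sigma_v}(z).
\]
For an event $\mathcal E\subseteq[q]^V$, let $\mu^\tau_z(\mathcal E)$ be the part of this sum coming from $\mathcal E$, divided by $Z_G^\tau(z)$.

\begin{thm}\label{thm:spin}
Assume~\eqref{eq:base}. Let $\GG$ be a family of bounded degree graphs such that $Z_G^\tau(z)\neq0$ for all $G\in\GG$, all boundary conditions $\tau$ and all $z\in U$. For each $z\in U$ there are $\varepsilon,C>0$ and $\beta\in(0,1)$ such that the following hold for every $G=(V,E)\in\GG$.
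\begin{enumerate}[label=\textup{(\alph*)}]
\item For all complex numbers $\eta_{v,a}$ and $\eta_{uv,a,c}$ of modulus at most $\varepsilon$,
\[
\sum_{\sigma:V\to[q]}\ \prod_{v\in V}b_{\sigma_v}(z)(1+\eta_{v,\sigma_v})\prod_{uv\in E}A_{\sigma_u\sigma_v}(z)(1+\eta_{uv,\sigma_u,\sigma_v})\neq0 .
\]
\item If $\tau$ and $\tau'$ coincide on $B_G(v,\ell)$, then $|\mu_z^\tau(\sigma_v=a)-\mu_z^{\tau'}(\sigma_v=a)|\le C\beta^\ell$ for all $a\in[q]$.
\item For every $\tau$, every free vertex $v$, every $a\in[q]$ and every $\ell\ge1$,
\[
\sum_{\substack{u\text{ free}\\ \dist(u,v)\ge\ell}}\max_{c\in[q]}\big|\mu_z^{\tau\cup\{u\mapsto c\}}(\sigma_v=a)-\mu_z^\tau(\sigma_v=a)\big|\le C\beta^\ell .
\]
\end{enumerate}
\end{thm}

So absence of Fisher zeros along a single path from infinite temperature excludes zeros under all small inhomogeneous changes of the fields and interactions. This is the form of zero-freeness that Dobrushin and Shlosman associate with complete analyticity.

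\subsection{Absence of zeros implies spectral independence}\label{ss:si}

Let $\mathbf I$ be drawn from the hard-core model on $G$ at $\lambda>0$. For $u\neq v$ the \emph{influence} of $v$ on $u$ is
\[
\Psi_G(v\to u):=\mathbb P[u\in\mathbf I\mid v\in\mathbf I]-\mathbb P[u\in\mathbf I\mid v\notin\mathbf I],
\]
and $\Psi_G(v\to v):=0$. The model is \emph{spectrally independent} on $\GG$ if the eigenvalues of the matrices $\Psi_H$ are bounded above, uniformly over all induced subgraphs $H$ of graphs in $\GG$.

\begin{prop}\label{prop:influence}
Let $\GG$ be as in Theorem~\ref{thm:lsm}, and suppose that it satisfies LSM at $\lambda>0$. Then there are $C>0$ and $\beta\in(0,1)$ such that for all $G\in\GG$, $v\in V(G)$ and $\ell\ge1$,
\[
\sum_{u:\,\dist(u,v)\ge\ell}|\Psi_G(v\to u)|\le C\beta^\ell .
\]
\end{prop}

The case $\ell=1$ bounds the absolute row sums of $\Psi_G$ and hence its eigenvalues. Chen, Liu and Vigoda~\cite{CLV21} proved that the Glauber dynamics of a spin system on an $n$-vertex graph of bounded degree mixes in $O(n\log n)$ steps if three conditions hold uniformly over all feasible boundary conditions: the system is spectrally independent, the non-zero marginals are bounded below, and the dynamics is irreducible. The last two are automatic for the hard-core model. Thus Theorem~\ref{thm:lsm}(a) and Proposition~\ref{prop:influence} give part~(2) of the Main Theorem.

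In the setting of Theorem~\ref{thm:spin}, suppose that $A(z)$ is non-negative and $b(z)$ is positive. Part~(c) bounds the absolute column sums of the influence matrices by $qC$, which gives spectral independence. Since all $Z_G^\tau(z)$ are positive, the non-zero marginals are bounded below~\cite[Section~2]{CFGZZ}. We obtain the following.

\begin{cor}
In the setting of Theorem~\ref{thm:spin}, let $z\in U$ be such that $A(z)$ is non-negative and $b(z)$ is positive. Then the spin system is spectrally independent on $\GG$. If its Glauber dynamics is irreducible under every feasible boundary condition, in particular if $A(z)$ is positive, then it mixes in $O(n\log n)$ steps.
\end{cor}

\subsection{Proof approach}\label{ss:approach}

As in~\cite{Reg}, Montel's theorem turns absence of zeros into a bound on $Q_v(S;\lambda)$, and hence on its Taylor coefficients after a change of coordinate. Regts then uses that the $k$th coefficient depends only on the ball of radius $k$. We use a second property: as a function of $S$, the $k$th coefficient is a polynomial of degree at most $k$. Because the family is closed under induced subgraphs, this polynomial is bounded on the whole cube $\{0,1\}^V$. Markov's inequality then bounds the sum of the absolute values of its partial derivatives at the cost of a factor $O(k^2)$, however many vertices the ball contains. In effect, the freedom to choose $S$ replaces the freedom to move the fugacities separately. There is an analogy with Forelli's theorem~\cite{For}, by which a function that is smooth at the origin and holomorphic on each complex line through it is holomorphic.

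To return to zeros, we write the perturbed partition function as a sum over sets of deleted vertices with small complex weights. We treat these vertices as a dilute gas and study its Mayer--Montroll equations~\cite{MM}. The usual analysis of these equations requires absolutely summable interactions, which we do not have. We show that they are nevertheless contracting for a norm that measures uniform approximation by polynomials of low degree. No positivity is used, so the argument works at complex parameters.

Section~\ref{sec:prelim} collects the analytic tools and Section~\ref{sec:contraction} proves the contraction. Section~\ref{sec:proofs} contains the proofs for the hard-core model and for multi-affine polynomials. General spin systems are treated in Section~\ref{sec:spin}, and we end with some remarks in Section~\ref{sec:conclusion}.

\section{Preliminaries on bounded polynomials and holomorphic functions}\label{sec:prelim}

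Every function $f:\{0,1\}^V\to\CC$ has a unique multi-affine extension to $\CC^V$, which we also denote by $f$. Its total degree is $\deg f$, and we put $\|f\|:=\max_S|f(S)|$. For $x\in[0,1]^V$ the value $f(x)$ is an average of values on the cube, so $|f(x)|\le\|f\|$. Products of functions on the cube satisfy $\deg(fg)\le\deg f+\deg g$. Fixing or negating coordinates does not increase the degree.

The first lemma is known. It belongs to the line of work on degree and sensitivity begun in~\cite{NS}; see~\cite{BB,FHKL} for bounded real functions.

\begin{lem}\label{lem:markov}
If $\deg f\le k$, then $\sum_{u\in V}|f(S\triangle\{u\})-f(S)|\le8k^2\|f\|$ for every $S\subseteq V$.
\end{lem}

\begin{proof}
For $T\subseteq V$ let $P(t):=f\big((1-t)\one_S+t\one_{S\triangle T}\big)$. This polynomial has degree at most $k$, is bounded by $\|f\|$ on $[0,1]$, and satisfies
\[
P'(0)=\sum_{u\in T}\big(f(S\triangle\{u\})-f(S)\big).
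\]
By Markov's inequality for polynomials, $|\operatorname{Re}P'(0)|$ and $|\operatorname{Im}P'(0)|$ are at most $2k^2\|f\|$. Apply this to the four sets $T$ on which the real or the imaginary part of the summand is positive or negative, and add the results.
\end{proof}

\begin{lem}\label{lem:bernstein}
For every $r>1$ there is a $\delta\in(0,1)$ such that, for any $V$ and $k$, we have $|f(x)|\le r^k\|f\|$ whenever $\deg f\le k$ and $x\in\CC^V$ satisfies $\|x\|_\infty\le\delta$.
\end{lem}

\begin{proof}
By Bernstein's lemma, a polynomial of degree at most $k$ that is bounded by $1$ on $[0,1/4]$ is bounded by $r^{k/4}$ inside an ellipse with foci $0$ and $1/4$ that depends only on $r$. Choose $\delta\in(0,1)$ so that this ellipse encloses the disc $|t|\le\delta$.

Write $x=\delta\sum_{j=0}^3\mathrm i^jx^{(j)}$ with $x^{(j)}\in[0,1]^V$. The polynomial $f\big(\sum_jt_jx^{(j)}\big)$ has degree at most $k$ in each $t_j$ and is bounded by $\|f\|$ on $[0,1/4]^4$. Apply Bernstein's lemma in each variable in turn, and take $t_j=\mathrm i^j\delta$.
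\end{proof}

\begin{defn}
Let $C>0$ and $\alpha\in(0,1)$. A function $f:\{0,1\}^V\to\CC$ is \emph{$(C,\alpha)$-tame} if $f=\sum_{k\ge0}f_k$ with $\deg f_k\le k$ and $\|f_k\|\le C\alpha^k$. A power series $\sum_jh_j(S)z^j$ whose coefficients are functions on $\{0,1\}^V$ is \emph{graded} if $\deg h_j\le j$ for all $j$.
\end{defn}

Sums and products of graded series are graded. So is the reciprocal of a graded series with non-zero constant term.

The next lemma is the change of coordinate used in the interpolation method. It shows that the values of a bounded holomorphic function with a graded Taylor series are tame.

\begin{lem}\label{lem:resum}
Let $U\ni0$ be a domain and let $K\subset U$ be compact. There are a compact set $K'\subset U$ and an $\alpha\in(0,1)$ with the following property. For each $z\in K$ there are numbers $\gamma_{k,j}$, $0\le j\le k$, such that every holomorphic function $h$ on $U$, with Taylor coefficients $h_j$ at $0$, satisfies
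\[
h(z)=\sum_{k\ge0}T_k,\qquad\text{where}\quad T_k:=\sum_{j\le k}\gamma_{k,j}h_j\quad\text{and}\quad|T_k|\le\alpha^k\max_{K'}|h| .
\]
\end{lem}

\begin{proof}
After passing to a subdomain containing $K\cup\{0\}$ we may assume that $U$ is bounded. Let $\varphi:B(0,1)\to U$ be a universal covering map with $\varphi(0)=0$. The open sets $\varphi(B(0,s))$ exhaust $U$, so one of them, with $s<1$, contains $K$. Fix $s'\in(s,1)$ and put $K':=\varphi(\overline{B(0,s')})$ and $\alpha:=s/s'$. Write $z=\varphi(t)$ with $|t|<s$, and let $T_k$ be the $k$th term of the Taylor series of $h\circ\varphi$, evaluated at $t$. It has the stated form because $\varphi(0)=0$, and the bound is Cauchy's estimate.
\end{proof}

Boundedness will come from Montel's theorem, as in~\cite{Reg}.

\begin{lem}\label{lem:montel}
Let $U\ni0$ be a domain. Let $\mathcal F(U)$ be the family of zero-free holomorphic functions $g$ on $U$ with $g(0)=1$ that are either constant or omit the value $1$ on $U\setminus\{0\}$. Then $\mathcal F(U)$ is uniformly bounded on each compact subset of $U$.
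\end{lem}

\begin{proof}
It suffices to show that every sequence $(g_n)$ of non-constant members has a locally bounded subsequence. The $g_n$ omit $0$ and $1$ on the domain $U\setminus\{0\}$. By Montel's theorem a subsequence converges locally uniformly there, either to a holomorphic function or to $\infty$. In the first case the maximum principle shows that it is bounded near $0$ as well. In the second case the holomorphic functions $1/g_n$ tend to $0$ on a small circle around $0$, which contradicts $1/g_n(0)=1$.
\end{proof}

\section{A contraction for tame ratios}\label{sec:contraction}

All our conclusions about zeros come from the following proposition. For $\eta\in\CC^V$ and $X\subseteq V$ we write $\eta^X:=\prod_{u\in X}\eta_u$.

\begin{prop}\label{prop:contraction}
For all $C>0$ and $\alpha\in(0,1)$ there is an $\varepsilon>0$ such that the following holds for every finite set $V$. Let $w:\{0,1\}^V\to\CC$ satisfy $w(\emptyset)\ne0$. Suppose that for each $u\in V$ there is a $(C,\alpha)$-tame function $g_u$ with
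\begin{equation}\label{eq:ratio}
w(X\cup\{u\})=g_u(X)\,w(X)\qquad\text{whenever }u\notin X.
\end{equation}
Then $\sum_{X\subseteq V}w(X)\eta^X\neq0$ for all $\eta\in\CC^V$ with $\|\eta\|_\infty\le\varepsilon$.
\end{prop}

\begin{proof}
Choose $r>1$ with $\alpha r^3<1$, and let $\delta$ be given by Lemma~\ref{lem:bernstein}. Choose $\varepsilon$ so small that
\begin{equation}\label{eq:theta}
\theta:=\frac2\delta\cdot\frac{\varepsilon Cr^3}{1-\alpha r^3}
\qquad\text{satisfies}\qquad
\theta\le\delta\quad\text{and}\quad\frac{2\theta}{\delta(r-1)}\le\frac12 .
\end{equation}
Fix $\eta$ with $\|\eta\|_\infty\le\varepsilon$. For $f:\{0,1\}^V\to\CC$ put $\Lambda(f):=\sum_Xw(X)\eta^Xf(X)$. We have to show that $\Lambda(1)\ne0$.

\smallskip
\emph{Step 1: the Mayer--Montroll identity.}
Order $V$, and for $Y\subseteq V$ let $Y_{<u}$ be the set of elements of $Y$ that precede $u$. Define
\[
h_u(X,Y):=\eta_u\,\one[u\notin X]\,g_u(X\cup Y_{<u}).
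\]
Adding the elements of a set $B$ to $X$ in increasing order and using~\eqref{eq:ratio}, we get
\[
w(X)\eta^X\prod_{u\in B}h_u(X,B)=
\begin{cases}
w(X\cup B)\,\eta^{X\cup B}&\text{if }X\cap B=\emptyset,\\
0&\text{otherwise.}
\end{cases}
\]
The sum of the right-hand side over $X$ is $\Lambda$ applied to the monomial $x^B$. For $f=\sum_Bc_Bx^B$ define
\[
(Mf)(X):=\sum_{B\neq\emptyset}c_B\prod_{u\in B}h_u(X,B).
\]
By linearity,
\begin{equation}\label{eq:MM}
\Lambda(f)=f(0)\Lambda(1)+\Lambda(Mf).
\end{equation}

\smallskip
\emph{Step 2: the norm.}
Put
\[
N(f):=\inf\Big\{\sum_{k\ge0}r^k\|f_k\| \;:\; f=\sum_{k\ge0}f_k,\ \deg f_k\le k\Big\}.
\]
This is a norm on the functions on $\{0,1\}^V$, and $N(f)\ge\|f\|$. By Lemma~\ref{lem:bernstein} we have $|f(x)|\le N(f)$ when $\|x\|_\infty\le\delta$. The Schwarz lemma, applied on the complex line through $x$, then gives
\begin{equation}\label{eq:schwarz}
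|f(x)-f(0)|\le\frac{2\|x\|_\infty}{\delta}\,N(f)\qquad\text{for }\|x\|_\infty\le\delta.
\end{equation}
We will show that $N(Mf)\le N(f)/2$.

\smallskip
\emph{Step 3: separating the two roles of $B$.}
In the definition of $Mf$, the set $B$ indexes a monomial of $f$ and is also an argument of $h_u$. If it did not appear as an argument, we could evaluate $f$ at a small vector and use~\eqref{eq:schwarz}. We arrange this by averaging over signs.

Let $\zeta$ be uniformly distributed on $\{-1,1\}^V$, and put
\[
\pi_\zeta(Y):=\prod_{u\in Y}\delta\zeta_u\prod_{u\notin Y}(1-\delta\zeta_u).
\]
For any function $F$ on the cube, $\sum_Y\pi_\zeta(Y)F(Y)$ is the value of its multi-affine extension at the point $\delta\zeta$. For a single sign we have
\begin{align*}
\mathbb E\big[(1+\zeta_u/\delta)\,\delta\zeta_u\big]&=1, &
\mathbb E\big[(1+\zeta_u/\delta)(1-\delta\zeta_u)\big]&=0,\\
\mathbb E[\delta\zeta_u]&=0, &
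\mathbb E[1-\delta\zeta_u]&=1 .
\end{align*}
Hence $\mathbb E\big[\pi_\zeta(Y)\prod_{u\in B}(1+\zeta_u/\delta)\big]$ equals $1$ if $Y=B$ and $0$ otherwise. It follows that
\begin{equation}\label{eq:decouple}
(Mf)(X)=\mathbb E\sum_Y\pi_\zeta(Y)\big(f(x)-f(0)\big),
\qquad\text{where }x_u:=(1+\zeta_u/\delta)\,h_u(X,Y).
\end{equation}

\smallskip
\emph{Step 4: the contraction.}
Let $g_u=\sum_kg_{u,k}$ be a tame decomposition. Define $h_{u,k}$ in the same way as $h_u$, with $g_{u,k}$ in place of $g_u$. Then $|h_{u,k}|\le\varepsilon C\alpha^k$. Moreover, $h_{u,k}$ has degree at most $k+1$ in $X$ for fixed $Y$, and degree at most $k$ in $Y$ for fixed $X$.

Fix $\zeta$. For $|t|\le r^3$ put
\[
x_u(t):=(1+\zeta_u/\delta)\sum_{k\ge0}t^{k+1}h_{u,k}(X,Y).
\]
Then $x(1)$ is the vector $x$ in~\eqref{eq:decouple}, and $\|x(t)\|_\infty\le\theta\le\delta$. Expand
\[
f(x(t))-f(0)=\sum_{j\ge1}F_j(X,Y)\,t^j .
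\]
Each $F_j$ is a linear combination of products $h_{u_1,k_1}\cdots h_{u_m,k_m}$ with $\sum_i(k_i+1)=j$. So it has degree at most $j$ in $X$ for fixed $Y$, and degree at most $j$ in $Y$ for fixed $X$. By~\eqref{eq:schwarz} and Cauchy's estimate,
\[
|F_j(X,Y)|\le\frac{2\theta}{\delta}\,N(f)\,r^{-3j}.
\]
The function $\widetilde F_j(X):=\sum_Y\pi_\zeta(Y)F_j(X,Y)$ therefore has degree at most $j$. Lemma~\ref{lem:bernstein}, applied in the variable $Y$, gives $\|\widetilde F_j\|\le(2\theta/\delta)N(f)r^{-2j}$. Thus, by~\eqref{eq:theta},
\[
N\Big(\sum_{j\ge1}\widetilde F_j\Big)\le\frac{2\theta}\delta\,N(f)\sum_{j\ge1}r^{-j}\le\frac12N(f).
\]
By~\eqref{eq:decouple}, $Mf$ is the average of $\sum_j\widetilde F_j$ over $\zeta$. Hence $N(Mf)\le N(f)/2$.

Now suppose that $\Lambda(1)=0$. Then~\eqref{eq:MM} gives $\Lambda(f)=\Lambda(M^nf)$ for all $f$ and $n$. Since $M^nf\to0$, the functional $\Lambda$ vanishes identically. But its value on the indicator of the point $\emptyset$ is $w(\emptyset)\ne0$, a contradiction.
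\end{proof}

\section{Proof of the Main Theorem}\label{sec:proofs}

As explained in the introduction, the Main Theorem follows from Theorem~\ref{thm:poly}, Theorem~\ref{thm:lsm}(a) and Proposition~\ref{prop:influence}. We prove these here, together with the rest of Theorem~\ref{thm:lsm}.

We will use the following identity. Let $p$ be multi-affine, let $S\subseteq V$ and $z\ne0$, and let $x\in\CC^V$ satisfy $\|x-z\one_S\|_\infty<|z|$. Put $t_u:=1-x_u/z$ for $u\in S$ and $t_u:=x_u/z$ for $u\notin S$, so that $\|t\|_\infty=\|x-z\one_S\|_\infty/|z|$. Interpolating each variable between $0$ and $z$ gives
\begin{equation}\label{eq:expand}
p(x)=\prod_{u\in V}(1-t_u)\cdot\sum_{X\subseteq V}p_{S\triangle X}(z)\prod_{u\in X}\frac{t_u}{1-t_u}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We may assume that $K$ contains a point $z_0\neq0$. By (i) and (ii), the function
\[
z\mapsto \frac{p_{S\triangle\{u\}}(z)}{p_S(z)}
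\]
belongs to $\mathcal F(U)$ for all $S$ and $u$. The coefficient of $z^j$ in $p_S(z)$ is the homogeneous part of $p$ of degree $j$, evaluated at $\one_S$. So the numerator and the denominator are graded as functions of $S$, and hence so is the quotient. By Lemmas~\ref{lem:resum} and~\ref{lem:montel}, for each $z\in K$ this quotient is a $(C,\alpha)$-tame function of $S$, where $C$ and $\alpha$ depend only on $U$ and $K$.

Fix $z\in K\setminus\{0\}$ and $S\subseteq V$. Then Proposition~\ref{prop:contraction} applies to $w(X):=p_{S\triangle X}(z)$. In view of~\eqref{eq:expand}, there is an $\varepsilon_1\in(0,1)$, depending only on $U$ and $K$, such that
\[
p(x)\ne0\qquad\text{whenever }\|x-z\one_S\|_\infty\le\varepsilon_1|z|.
\]
Put $\rho:=\varepsilon_1|z_0|/2$ and $\varepsilon:=\varepsilon_1\rho$. The last display covers all $z\in K$ with $|z|\ge\rho$. For $z=z_0$ and $S=\emptyset$ it shows that $p(x)\ne0$ when $\|x\|_\infty\le2\rho$, and this covers $|z|<\rho$.
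\end{proof}

Now fix $G=(V,E)\in\GG$ and an ordering of $V$. Let $\Delta\ge1$ bound the degrees in $\GG$. If $v_1,\dots,v_d$ are the neighbours of $v$ in $G$, in order, then a telescoping product gives Weitz's recursion~\cite{Wei}
\begin{equation}\label{eq:recursion}
R_v(S)=\frac{\lambda\,\one[v\in S]}{\prod_{i=1}^d\big(1+R_{v_i}(S\setminus\{v,v_1,\dots,v_{i-1}\})\big)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lsm}(a)]
The function $\lambda\mapsto Q_v(S;\lambda)$ belongs to $\mathcal F(U)$. Its Taylor series at $0$ is graded, being a quotient of graded series. Induction on $j$ in~\eqref{eq:recursion} shows that the coefficient of $\lambda^j$ in $R_v(S)$, and hence in $Q_v(S)$, depends only on $S\cap B_G(v,j)$. So the term $T_k$ of Lemma~\ref{lem:resum} has degree at most $k$ in $S$ and depends only on $S\cap B_G(v,k)$. By Lemma~\ref{lem:montel} it is $O(\alpha^k)$, uniformly in $G$, $v$ and $S$. Take $P_\ell:=\sum_{k\le\ell}T_k$.
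\end{proof}

Suppose that LSM holds at $\lambda$. Put $f_0:=P_0$ and $f_k:=P_k-P_{k-1}$ for $k\ge1$. The constant $P_0$ is bounded because $Q_v(\emptyset)=1$. So there is a $C_1$, independent of $G$ and $v$, such that
\begin{equation}\label{eq:series}
Q_v=\sum_{k\ge0}f_k,\qquad\deg f_k\le k,\qquad\|f_k\|\le C_1\alpha^k,
\end{equation}
and $f_k$ depends only on the coordinates in $B_G(v,k)$.

\begin{proof}[Proof of Theorem~\ref{thm:lsm}(b)]
Put $w(X):=Z_{V\setminus X}(\lambda^\star)$ and $g_u(X):=Q_u(V\setminus X;\lambda^\star)$. Then~\eqref{eq:ratio} holds, and $g_u$ is $(C_1,\alpha)$-tame by~\eqref{eq:series}. Apply Proposition~\ref{prop:contraction}, and then~\eqref{eq:expand} with $S=V$ and $z=\lambda^\star$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:influence}]
For $u\ne v$, the covariance of the events $u\notin\mathbf I$ and $v\notin\mathbf I$ equals $Q_u(V)\big(Q_v(V\setminus\{u\})-Q_v(V)\big)$. Dividing it by $Q_v(V)(1-Q_v(V))$ gives $\Psi_G(v\to u)$. We have $Q_u(V)\le1$, $Q_v(V)\ge(1+\lambda)^{-1}$ and $1-Q_v(V)\ge\lambda(1+\lambda)^{-\Delta-1}$. Hence
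\[
|\Psi_G(v\to u)|\le\lambda^{-1}(1+\lambda)^{\Delta+2}\,\big|Q_v(V\setminus\{u\})-Q_v(V)\big| .
\]
If $\dist(u,v)\ge\ell$, then only the terms with $k\ge\ell$ in~\eqref{eq:series} depend on $u$. So Lemma~\ref{lem:markov} gives
\[
\sum_{u:\,\dist(u,v)\ge\ell}\big|Q_v(V\setminus\{u\})-Q_v(V)\big|\le8C_1\sum_{k\ge\ell}k^2\alpha^k .
\]
This is $O(\beta^\ell)$ for any $\beta\in(\alpha,1)$.
\end{proof}

It remains to compare LSM with the other mixing conditions. Unfolding~\eqref{eq:recursion} for $v\in S$, and omitting absent vertices, produces the \emph{tree of self-avoiding walks} of $(G[S],v)$. The subtree below any of its vertices is the tree of self-avoiding walks of an induced subgraph. Following~\cite{PRR}, the family $\GG$ satisfies \emph{VSSM} at $\lambda>0$ if there are $C>0$ and $\alpha\in(0,1)$ such that, in all these trees and for all $\ell\ge1$, changing a boundary condition at depth $\ell$ changes the ratio at the root by at most $C\alpha^\ell$.

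\begin{proof}[Proof of Theorem~\ref{thm:lsm}(c)]
Assume LSM. A boundary condition at distance $\ell\ge2$ from $v$ deletes only vertices at distance at least $\ell-1$, so it does not affect $P_{\ell-2}$. Since $R_v=1/Q_v-1$ and $Q_v\ge(1+\lambda)^{-1}$, SSM follows.

Now assume VSSM. We first rederive a gradient estimate from~\cite{PRR}. In a tree of self-avoiding walks, assign values $y_u\in[0,\lambda]$ to the vertices at depth $n$. Let $R_w$ be the resulting ratio at a vertex $w$, and let $F(y)$ be the ratio at the root. If $u=w_0,w_1,\dots,w_n$ is the path from $u$ to the root, then
\[
\frac{\partial F}{\partial y_u}=(-1)^n\prod_{j=1}^n\frac{R_{w_j}}{1+R_{w_{j-1}}}.
\]
For $j\ge1$ we have $R_{w_j}\ge\lambda(1+\lambda)^{-\Delta}$. By monotonicity and VSSM, $R_{w_j}$ varies by at most $C\alpha^j$ as $y$ varies. So the values of $\partial F/\partial y_u$ at any two points differ by at most a factor $C_2$ that is independent of $n$. All partial derivatives have the same sign, and integration along the diagonal gives
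\[
\|\nabla F(y)\|_1\le\frac{C_2}\lambda\,|F(\lambda,\dots,\lambda)-F(0,\dots,0)|\le\frac{C_2C}{\lambda}\,\alpha^n .
\]
Fix $n$ so that this is at most $1/4$. Only finitely many functions $F$ occur. Hence there is a $\kappa\in(0,1/2)$ such that each of them is holomorphic, with $\|\nabla F\|_1\le1/2$, when all its arguments lie within distance $\kappa$ of $[0,\lambda]$.

For $v\in S$, unfolding~\eqref{eq:recursion} $n$ times gives $R_v(S)=F\big((R_{u_i}(S\setminus D_i))_i\big)$. The function $F$, the vertices $u_i\in B_G(v,n)$ and the sets $D_i\ni v$ are determined by $S\cap B_G(v,n)$. Put $m:=(\Delta+1)^n$, which is at least $n$ and at least $|B_G(v,n)|$. Define recursively
\[
\widetilde R_v(S;t):=t^m\,F\big((\widetilde R_{u_i}(S\setminus D_i;t))_i\big)\quad\text{for }v\in S,
\]
and $\widetilde R_v(S;t):=0$ for $v\notin S$. Then $\widetilde R_v(S;1)=R_v(S)$, and $\widetilde R_v(S;t_0)\in[0,\lambda]$ for $t_0\in[0,1]$.

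Let $U_0$ be a neighbourhood of $[0,1]$, so small that every $t\in U_0$ satisfies $|t^m-t_0^m|(\lambda+\kappa)\le\kappa/2$, where $t_0$ is the point of $[0,1]$ nearest to $t$. We take $U_0$ to be a domain. Induction on $|S|$ shows that $\widetilde R_v(S;\cdot)$ is holomorphic on $U_0$ and that
\[
|\widetilde R_v(S;t)-\widetilde R_v(S;t_0)|\le|t^m-t_0^m|(\lambda+\kappa)+\kappa/2\le\kappa .
\]

We claim that the coefficient of $t^k$ in $\widetilde R_v(S;t)$ has degree at most $k$ and depends only on $S\cap B_G(v,k)$. For $k<m$ it vanishes. Let $k\ge m$ and fix $S\cap B_G(v,n)$. The coefficient is then a linear combination of products of coefficients of the $\widetilde R_{u_i}$ whose orders add up to $k-m$. The indicator of a given value of $S\cap B_G(v,n)$ has degree at most $m$. So the claim follows by induction on $k$.

The function $1/(1+\widetilde R_v(S;t))$ has the same property, and it is bounded by $2$ on $U_0$. Lemma~\ref{lem:resum}, applied on $U_0$ at $t=1$, gives LSM as in the proof of part~(a).
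\end{proof}

\section{One parameter suffices for general spin systems}\label{sec:spin}

In this section we prove Theorem~\ref{thm:spin}. With three or more states, absence of zeros does not prevent a marginal from taking the value $1$, so Montel's theorem no longer applies. We replace it by a theorem of Cartan~\cite{Car}; see also~\cite{Ere} and~\cite[Chapter~VIII]{Lan}.

Consider a sequence of tuples $(f_0,\dots,f_q)$ of zero-free holomorphic functions on the unit disc with $f_0+\dots+f_q=0$. A set $J$ of indices is a \emph{C-class} for this sequence if, for some $k\in J$, the quotients $f_j/f_k$ with $j\in J$ are locally uniformly bounded and $\sum_{j\in J}f_j/f_k$ tends to $0$ locally uniformly.

\begin{thm}[Cartan]\label{thm:cartan}
Every such sequence has a subsequence for which either $\{0,\dots,q\}$ is a C-class or there are two disjoint C-classes.
\end{thm}

From now on we assume the hypotheses of Theorem~\ref{thm:spin}. We call an event \emph{elementary} if it prescribes the state of one vertex, or the states of the two ends of an edge. These one or two vertices form its \emph{support}.

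\begin{lem}\label{lem:spinbounded}
The functions $z\mapsto\mu_z^\tau(\mathcal E)$ are locally bounded on $U$, uniformly over $G\in\GG$, boundary conditions $\tau$ and elementary events $\mathcal E$.
\end{lem}

\begin{proof}
The value on an edge event is a product of two vertex marginals, the second with one more vertex fixed. So it suffices to consider the event $\sigma_v=a$ for a free vertex $v$. By exhaustion we may assume that $U$ is bounded.

Remove from $U$ the discrete set of zeros of the entries of $A$ and $b$. This leaves a domain $U'\ni0$. Let $\varphi:B(0,1)\to U'$ be a universal covering map with $\varphi(0)=0$. Put $f_0:=-1$ and $f_a(t):=\mu^\tau_{\varphi(t)}(\sigma_v=a)$ for $a\in[q]$. These functions add up to $0$. They have no zeros, because $\mu^\tau_z(\sigma_v=a)$ equals $Z_G^{\tau\cup\{v\mapsto a\}}(z)/Z_G^\tau(z)$ times a product of entries of $A(z)$ and $b(z)$.

By~\eqref{eq:base}, the values $f_a(0)=b_a(0)/\sum_cb_c(0)$ are positive and do not depend on $G$, $\tau$ or $v$. For any sequence of such tuples, a C-class $J$ must therefore satisfy $\sum_{j\in J}f_j(0)=0$. This forces $J=\{0,\dots,q\}$. By Theorem~\ref{thm:cartan}, along a subsequence all quotients $f_j/f_k$ are locally bounded for some $k$. In particular $1/f_k$ is locally bounded. It is zero-free and has a fixed non-zero value at $0$, so by Hurwitz's theorem $f_k$ is locally bounded as well. Hence so are all the $f_j$.

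Thus the marginals are locally bounded on $U'$. They are holomorphic on $U$, and the maximum principle extends the bound over the removed points.
\end{proof}

\begin{lem}\label{lem:spinseries}
For each $z\in U$ there are $C>0$ and $\alpha\in(0,1)$ such that, for every $G\in\GG$ and every elementary event $\mathcal E$, we can write
\[
\mu_z^\tau(\mathcal E)=\sum_{k\ge0}T_k(\tau)\qquad\text{with }|T_k(\tau)|\le C\alpha^k\text{ for all }\tau.
\]
Here $T_k$ is a sum of functions, each of which depends on $\tau$ at no more than $k+2$ vertices, all within distance $k$ of the support of $\mathcal E$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:resum} and~\ref{lem:spinbounded}, it suffices to show that the $k$th Taylor coefficient of $\mu_z^\tau(\mathcal E)$ at $z=0$ is such a sum.

For small $z$, let $\nu$ be the complex product measure of total mass one that agrees with $\tau$ and is proportional to $b(z)$ at every free vertex. For an edge $e=uv$, let $W_e:=A_{\sigma_u\sigma_v}(z)-1$ if $e$ has a free end, and $W_e:=0$ otherwise. Then $W_e=O(z)$, and $\mu_z^\tau(\mathcal E)$ is the value of
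\[
\frac{\nu\big(\one_{\mathcal E}\prod_e(1+s_eW_e)\big)}{\nu\big(\prod_e(1+s_eW_e)\big)}
\]
when all $s_e$ equal $1$. Expand this quotient as a power series in the $s_e$. The coefficient of a monomial of degree $j$ is $O(z^j)$, so only monomials of degree at most $k$ contribute to the coefficient of $z^k$.

Let $L$ be the set of edges occurring in such a monomial. Its coefficient does not change if we set $s_e=0$ for $e\notin L$. So it depends on $\tau$ only on the support of $\mathcal E$ and at the ends of the edges in $L$. If a connected component of $L$ misses the support, then this component contributes the same factor to the numerator and to the denominator, and the coefficient vanishes. Otherwise at most $k+2$ vertices are involved, all within distance $k$ of the support.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
Part~(b) follows from Lemma~\ref{lem:spinseries}, since $T_k(\tau)=T_k(\tau')$ for $k\le\ell$.

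For~(c), choose for each free $u\ne v$ a state $c_u$ that attains the maximum. For a set $S$ of such vertices, let $\tau_S$ extend $\tau$ by $u\mapsto c_u$ for $u\in S$. The function $S\mapsto T_k(\tau_S)$ has degree at most $k+2$, and it depends only on $S\cap B_G(v,k)$. By Lemma~\ref{lem:markov} at $S=\emptyset$, the sum in~(c) is at most $8C\sum_{k\ge\ell}(k+2)^2\alpha^k$. This is $O(\beta^\ell)$ for any $\beta\in(\alpha,1)$.

For~(a), let $\mathcal V$ be the set of elementary events; it indexes the numbers $\eta$. For $X\subseteq\mathcal V$, let $w(X)$ be the total unperturbed weight of the configurations that lie in every event of $X$. Expanding the products shows that the sum in~(a) equals $\sum_Xw(X)\eta^X$. By hypothesis $w(\emptyset)\ne0$.

Let $\tau(X)$ assign to each vertex the smallest state prescribed for it by an event of $X$, and leave the vertex free if there is none. Put $g_{\mathcal E}(X):=\mu_z^{\tau(X)}(\mathcal E)$. If the events in $X$ prescribe two different states at some vertex, then both sides of~\eqref{eq:ratio} vanish. Otherwise $w(X)$ is $Z_G^{\tau(X)}(z)$ times the weight of the fixed vertices and of the edges between them, and~\eqref{eq:ratio} holds by the definition of $\mu_z^{\tau(X)}$.

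The value of $\tau(X)$ at a vertex depends on at most $m:=q+\Delta q^2$ coordinates of $X$, where $\Delta$ bounds the degrees. So $X\mapsto T_k(\tau(X))$ has degree at most $m(k+2)$, and $g_{\mathcal E}$ is $(C\alpha^{-2},\alpha^{1/m})$-tame. Proposition~\ref{prop:contraction}, applied on the ground set $\mathcal V$, completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Part~(2) of the Main Theorem has no converse. At $\lambda=1$ the hard-core model is spectrally independent on all trees~\cite{EHSV}, and so it mixes in $O(n\log n)$ steps on trees of bounded degree. On trees of maximum degree $6$, however, SSM fails at $\lambda=1$, since the uniqueness threshold is $5^5/4^6<1$. By Theorem~\ref{thm:lsm}, no zero-free domain joins $0$ to $1$ for this family. Among families of bounded degree graphs closed under induced subgraphs, the Glauber dynamics thus succeeds in strictly more cases than interpolation in the fugacity.

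We have used that the zero-free domain contains $0$, because this is where the Taylor series is graded. Some assumption of this kind is needed in Theorem~\ref{thm:spin}: a constant positive matrix $A$ and vector $b$ give no zeros at all, whatever the mixing properties of the model. For the hard-core model we do not know whether absence of univariate zeros in a small disc around $\lambda^\star>0$ already implies LSM, or spectral independence, at $\lambda^\star$.

Finally, we do not know whether condition~(ii) can be dropped from Theorem~\ref{thm:poly}. It is used only to bound the ratios $p_{S\triangle\{u\}}/p_S$ on compact subsets of $U$, and any other source of such a bound would serve equally well.

\end{document}
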